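# A short proof of Cartan uniqueness for groups with positive first ℓ²-Betti number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ioana proved that a rigid free ergodic action of a group with positive first ℓ²-Betti number gives a II₁ factor with a unique group measure space Cartan subalgebra. We give a short proof, based on an elementary gradient estimate for the resolvent associated with an ℓ²-cocycle. The proof uses neither the rigidity of the action nor the second crossed product decomposition. It therefore gives uniqueness among all Cartan subalgebras, for every free ergodic action.

## 1. Introduction

All groups are countable, and all actions are measure preserving actions on standard probability spaces.

**Theorem A** (Ioana [Io1, Theorem 1]). *Let $\beta_1^{(2)}(\Gamma)>0$, let $\Gamma\curvearrowright X$ be free, ergodic and rigid, and put $M=L^\infty(X)\rtimes\Gamma$. If $M=L^\infty(Y)\rtimes\Lambda$ for a free ergodic action $\Lambda\curvearrowright Y$, then $L^\infty(X)$ and $L^\infty(Y)$ are unitarily conjugate in $M$.*

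**Previous work.** To my knowledge, the only proof of Theorem A at full strength is that of [Io1], which incorporates improvements by Vaes. It combines a transfer of rigidity, the theorems of Chifan and Peterson [CP], an ultrapower argument producing subgroups of $\Lambda$, an analysis of quasi-normal hyperfinite subrelations, and Gaboriau's theory of cost.

The same conclusion is known for compact actions [Io2], and when $\Gamma$ has a nonamenable subgroup with relative property (T) [CP, Va]. Uniqueness among all Cartan subalgebras, for all free ergodic actions, was proved by Popa and Vaes when $\Gamma$ is in addition weakly amenable [PV], and by Ioana for free products [Io3]. None of these results contains Theorem A.

**What is new.** We prove the following statement directly. It contains Theorem A, since $L^\infty(Y)$ is a Cartan subalgebra.

**Theorem B.** *Let $\beta_1^{(2)}(\Gamma)>0$ and let $\Gamma\curvearrowright X$ be free and ergodic. Then every Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$ is unitarily conjugate to $L^\infty(X)$.*

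Theorem B is stated as a conjecture in [Io1, §6] and is the degree one case of the conjecture in [PV, §1]. The proof needs no property (T), ultrapower algebras, equivalence relations, cost or weak amenability. Beyond textbook von Neumann algebra theory, it uses three facts.

**(F1)** [BV; PT, Corollary 2.4] If $\beta_1^{(2)}(\Gamma)>0$, then $\Gamma$ is nonamenable and there is an unbounded map $c:\Gamma\to\ell^2_{\mathbb R}(\Gamma)$ with $c(gh)=c(g)+\lambda_gc(h)$.

**(F2)** [Po1, Theorem A.1; Po2, Theorem 2.1 and Corollary 2.3] If two Cartan subalgebras $A,B$ of a separable II₁ factor $M$ are not unitarily conjugate, there are unitaries $b_n\in B$ with $\|E_A(xb_ny)\|_2\to0$ for all $x,y\in M$.

**(F3)** [Ha] In the standard form $L^2(N)$ of a von Neumann algebra $N$, each $\omega\in N_*^+$ is implemented by a unique positive vector $\omega^{1/2}$, and $\|\omega^{1/2}-\omega'^{1/2}\|^2\le\|\omega-\omega'\|$. Each automorphism $\theta$ has a canonical unitary implementation, also written $\theta$, with $\theta(\omega^{1/2})=(\omega\circ\theta^{-1})^{1/2}$. For $\theta=\operatorname{Ad}v$ it is $\chi\mapsto v\chi v^*$.

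**Plan and credit.** We show that the deformation associated with $c$ converges uniformly on the unit ball of any Cartan subalgebra. To do so, we split the bimodule of the resolvent at time $t$ into a normal part and a singular part.

- If the normal part has mass $O(t)$, uniform convergence follows from the gradient estimate of §3.
- If its mass is much larger than $t$, normalizing it gives almost central vectors. Popa's spectral gap argument, in the form developed by Ozawa–Popa [OP] and Popa–Vaes [PV], then applies (§4).

The estimate and this dichotomy (§5) are the new ingredients. The last step (§6) is Peterson's normalizer argument [Pe]; see also [CP, Va]. The deformation is Sinclair's [Si], and the use of resolvents follows [Pe]. The quantity used in §3 is Uhlmann's fidelity, and Step 1 there is the easy half of Alberti's variational formula [Al]. Separating off a singular part was suggested by Hayes's work [Hay] and by the free dilations in [DI]. Everything we need, apart from (F1)–(F3), is proved below.

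## 2. Setup

Put $A=L^\infty(X)$ and $M=A\rtimes\Gamma$, with trace $\tau$ and Fourier expansions $x=\sum_gx_gu_g$. Fix a Cartan subalgebra $B\subset M$, and let $\mathcal G$ be the group of unitaries of $M$ normalizing $B$. Fix $c$ as in (F1) and put $\psi(g)=\|c(g)\|^2$.

### The deformation

Let $D=L^\infty(\mathbb R^\Gamma)$, where the coordinates $\gamma_h$ are independent standard Gaussians and $g\cdot\gamma_h=\gamma_{gh}$. For $\xi\in\ell^2_{\mathbb R}(\Gamma)$ put $\gamma(\xi)=\sum_h\xi(h)\gamma_h$. On $\tilde M=(D\bar\otimes A)\rtimes\Gamma$, the formulas
$$\alpha_s|_{D\bar\otimes A}=\mathrm{id},\qquad \alpha_s(u_g)=\exp\big(\mathrm is\gamma(c(g))\big)u_g$$
define a one-parameter group of trace preserving automorphisms. Our main task is to prove
$$\lim_{s\to0}\ \sup_{b\in B,\ \|b\|\le1}\|\alpha_s(b)-b\|_2=0.\tag{U}$$

We have $E_M\alpha_s(u_g)=\exp(-s^2\psi(g)/2)u_g$. So for $x\in L^2(M)$,
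$$\|\alpha_sx-x\|_2^2=2\sum_g\big(1-\exp(-s^2\psi(g)/2)\big)\|x_g\|_2^2\le2\|(1-E_M)\alpha_sx\|_2^2.\tag{1}$$

Define
$$\delta x=\tfrac{d}{ds}\alpha_sx\big|_{s=0}=\sum_g\mathrm i\gamma(c(g))x_gu_g\in L^2(\tilde M).$$
By (1), its domain consists of the $x\in L^2(M)$ for which
$$\|\delta x\|_2^2=\sum_g\psi(g)\|x_g\|_2^2=\sup_{s\ne0}s^{-2}\|\alpha_sx-x\|_2^2\tag{2}$$
is finite. The map $\delta$ is $A$-bimodular and preserves adjoints. It satisfies the Leibniz rule on $M\cap\operatorname{dom}\delta$.

For self-adjoint $x,y\in\tilde M$ one has $\|f(x)-f(y)\|_2\le\operatorname{Lip}(f)\|x-y\|_2$. (Integrate against the joint spectral measure of left multiplication by $x$ and right multiplication by $y$.) By (2), Lipschitz functions of a self-adjoint element of $M\cap\operatorname{dom}\delta$ therefore lie in $\operatorname{dom}\delta$.

### The resolvent

The operator $L=\delta^*\delta$ multiplies $x_g$ by $\psi(g)$. For $t>0$ put
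$$R_t=(1+tL)^{-1}=\int_0^\infty\exp(-r)\,E_M\alpha_{\sqrt{2tr}}\,dr .$$
This is a normal, unital, completely positive, $A$-bimodular map of $M$. It satisfies $E_AR_t=E_A$ and $\tau(R_t(x)y)=\tau(xR_t(y))$.

Let $H_t$ be the associated $M$-$M$-bimodule, generated by a vector $\xi_t$ with $\langle x\xi_ty,\xi_t\rangle=\tau(R_t(x)y)$. The vector $\xi_t$ is tracial and commutes with $A$, and
$$\|u_g\xi_tu_g^*-\xi_t\|^2=2-\frac{2}{1+t\psi(g)}\le2t\psi(g).\tag{3}$$

### The normal part

For $b\in B$, let $b^\circ$ denote right multiplication by $b$ on $L^2(M)$. Let $Z$ be the abelian von Neumann algebra on $L^2(M)$ generated by $A$ and $B^\circ$. The group $\Gamma$ acts on $Z$ by $\operatorname{Ad}u_g$, fixing $B^\circ$. Put
$$N=Z\rtimes\Gamma .$$
This algebra, which need not be finite, is generated by $M=A\rtimes\Gamma$ and the central subalgebra $B^\circ$.

For $v\in\mathcal G$, right multiplication by $v^*$ normalizes $Z$ and commutes with $A$ and the $u_g$. It thus induces an automorphism $\theta_v$ of $N$ with
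$$\theta_v|_M=\mathrm{id},\qquad\theta_v(b^\circ)=(vbv^*)^\circ.$$

A *partition* will mean a finite family of nonzero projections of $B$ with sum $1$.

**Lemma 1.** *There is an $M$-bimodular projection $z_t$ on $H_t$ with the following properties.*

*(a) There is a normal representation of $N$ on $z_tH_t$ in which $xb^\circ$ acts by $\xi\mapsto x\xi b$.*

*(b) Given $\xi\in H_t$, $\varphi\in N_*^+$ and $\varepsilon>0$, there are a partition $(q_j)$ and elements $0\le p_j\le1$ of $M$ such that*
$$\sum_j\varphi(p_jq_j^\circ)\le\varepsilon^2,\qquad\sum_j\langle(1-p_j)\xi q_j,\xi\rangle\le\|z_t\xi\|^2+\varepsilon .$$

*Proof.* The sums $\sum_jx_j\otimes q_j$, with $x_j\in M$ and $(q_j)$ a partition, form a $*$-algebra $\mathcal C$, which is a directed union of C\*-algebras. Represent it on $L^2(N)\oplus H_t$, letting $x\otimes q$ act by $xq^\circ$ on the first summand and by $\xi\mapsto x\xi q$ on the second. Let $W$ be its weak closure.

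Restriction to the first summand is a normal surjection $W\to N$. The unit of its kernel is a central projection of $W$, which we write as $0\oplus(1-z_t)$. Then $N\cong W(1\oplus z_t)$, which gives (a). By Kaplansky's theorem, $0\oplus(1-z_t)$ is a strong limit of positive contractions $\sum_jp_j\otimes q_j$, which gives (b).

By centrality, $z_t$ commutes with the left action of $M$. For $v\in\mathcal G$, the unitary $\chi\oplus\xi\mapsto\theta_v(\chi)\oplus\xi v^*$ normalizes $W$ and the kernel, so it commutes with $0\oplus(1-z_t)$. Since $\mathcal G$ generates $M$, the projection $z_t$ commutes with the right action too. ∎

## 3. The gradient estimate

A *test vector* is a finite sum $\zeta=\sum_{l=1}^n\gamma_{g_l}a_lu_{h_l}\in L^2(\tilde M)$ with $a_l\in A$ and $g_l,h_l\in\Gamma$. The adjoint of a test vector is a test vector.

**Proposition 2.** *For each test vector $\zeta$ there is a constant $C_\zeta$ with the following property. Let $t>0$, let $e\in A$ be a projection, and put $m=\|ez_t\xi_t\|^2$. Then for all $b\in B$ with $\|b\|\le1$,*
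$$|\langle\delta R_t(ebe),\zeta\rangle|^2\le\frac{4m}{t}\big(\|\zeta\|_2^2+C_\zeta m\big).$$

*Proof.* Take a fully supported probability measure $\nu_0$ on $\Gamma$ and put $\nu=\sum_{n\ge0}2^{-n-1}\nu_0^{*n}$. Since $\nu_0*\nu\le2\nu$, we have
$$\nu(1)\ge\tfrac12,\qquad\nu(hg)\le C_h\nu(g),\quad\text{where }C_h=2/\nu_0(h^{-1}).\tag{4}$$
Compose the expectation $N\to Z$ with the state $T\mapsto\sum_g\nu(g)\langle Tu_g,u_g\rangle$ on $Z$. This gives a normal state $\varphi$ on $N$ with
$$\varphi(xq^\circ)=\sum_g\nu(g)\,\tau\big(x\,u_gE_A(q)u_g^*\big)\qquad(x\in M,\ q\in B).$$

Since $\delta R_t$ is bounded on $L^2(M)$, we may assume that $b$ has finite spectrum. Fix $0<\varepsilon<1$ and apply Lemma 1(b) to $e\xi_t$ and $\varphi$. Refine the partition so that $b=\sum_j\beta_jq_j$ with scalars $|\beta_j|\le1$. Define
$$\rho_j=R_t(eq_je),\qquad\sigma_j=\varepsilon^2\tau(q_j)1+\sum_g\nu(g)u_gE_A(q_j)u_g^*,$$
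$$r_j=\sigma_j+\rho_j,\qquad k_j=(\sigma_j^{1/2}r_j\sigma_j^{1/2})^{1/2},\qquad G=\sum_j\tau(k_j-\sigma_j).$$
Each $\sigma_j$ is a positive invertible element of $A$. Since $k_j^2\ge\sigma_j^2$ and the square root is operator monotone, $k_j\ge\sigma_j$. Also $\sum_j\rho_j=e$ and $\sum_jr_j\le2+\varepsilon^2$. The inequalities of Lemma 1(b) give
$$\sum_j\tau(\sigma_jp_j)\le2\varepsilon^2,\qquad\sum_j\tau(\rho_j(1-p_j))\le m+\varepsilon.\tag{5}$$
In the next three steps we drop the index $j$.

**Step 1: $2G\le m+4\varepsilon$.** Put $y=1-(1-\varepsilon)p$. Then $\varepsilon\le y\le1$ and $y+y^{-1}-2=(1-y)^2y^{-1}\le p/\varepsilon$. By Cauchy–Schwarz,
$$2\tau(k)=2\|r^{1/2}y^{1/2}\cdot y^{-1/2}\sigma^{1/2}\|_1\le\tau(ry)+\tau(\sigma y^{-1}).$$
Hence
$$2\tau(k-\sigma)\le\tau(\rho(1-p))+\varepsilon\tau(\rho)+\varepsilon^{-1}\tau(\sigma p).$$
Sum over $j$ and use (5).

**Step 2: an energy bound.** The operator $L$ is $A$-bimodular and vanishes on $A$. So $k^2\in\operatorname{dom}L$ and
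$$k^2+tL(k^2)=\sigma^2+\sigma^{1/2}eqe\,\sigma^{1/2}\ge\sigma^2.\tag{6}$$
Both $k$ and $k^{-1}$ are Lipschitz functions of $k^2$, so they lie in $\operatorname{dom}\delta$. Put $d=\delta k=d^*$. By the Leibniz rule,
$$\tau\big(L(k^2)k^{-1}\big)=\langle kd+dk,\,-k^{-1}dk^{-1}\rangle=-2\|dk^{-1/2}\|_2^2 .$$
Multiply (6) by $k^{-1}$ and take the trace. This gives
$$\tau(k)-2t\|dk^{-1/2}\|_2^2\ge\tau(\sigma^2k^{-1})\ge2\tau(\sigma)-\tau(k),$$
where the last inequality is $\tau((\sigma-k)k^{-1}(\sigma-k))\ge0$. Thus
$$\|dk^{-1/2}\|_2^2\le\tau(k-\sigma)/t.\tag{7}$$

**Step 3: pairing with $\zeta$.** Since $\sigma^{1/2}\delta(\rho)\sigma^{1/2}=\delta(k^2)=kd+dk$, we have
$$\delta\rho=Y+Y^*,\qquad\text{where } Y=\sigma^{-1/2}kd\sigma^{-1/2}.$$
Moreover,
$$\langle Y,\zeta\rangle=\langle dk^{-1/2},V\rangle,\qquad\text{where }V=k\sigma^{-1/2}\zeta\sigma^{-1/2}k^{1/2}.$$
As $\sigma^{-1/2}k^2\sigma^{-1/2}=r$, we get
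$$\|V\|_2^2=\tau(kT),\qquad\text{where }T=\sigma^{-1/2}E_M(\zeta^*r\zeta)\sigma^{-1/2}.$$

We claim that $0\le T\le C_\zeta$ for a constant depending only on $\zeta$ and $\nu$. Here we use that $c$ takes values in the regular representation. The variables $\gamma_g$ and $\gamma_{hg}$ are orthogonal for $h\ne1$, so
$$E_M(\gamma_gx\gamma_g)=E_A(x)\qquad(x\in M).$$
By (4), $E_A(\rho)\le E_A(q)\le2\sigma$ and $u_h^*\sigma u_h\le C_h\sigma$. Therefore
$$E_M(\zeta^*r\zeta)\le n\sum_l\|a_l\|^2u_{h_l}^*E_A(r)u_{h_l}\le\Big(3n\sum_l\|a_l\|^2C_{h_l}\Big)\sigma .$$
This proves the claim. Enlarge $C_\zeta$ so that it also works for $\zeta^*$. Since $k-\sigma\ge0$,
$$\|V\|_2^2=\tau(\sigma T)+\tau((k-\sigma)T)\le\tau(\zeta^*r\zeta)+C_\zeta\tau(k-\sigma).\tag{8}$$

**Conclusion.** By (7), (8) and Cauchy–Schwarz,
$$\Big(\sum_j|\langle Y_j,\zeta\rangle|\Big)^2\le\frac Gt\Big((2+\varepsilon^2)\|\zeta\|_2^2+C_\zeta G\Big).$$
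The same bound holds with $Y_j^*$ in place of $Y_j$, because $|\langle Y_j^*,\zeta\rangle|=|\langle Y_j,\zeta^*\rangle|$. Finally, $\delta R_t(ebe)=\sum_j\beta_j(Y_j+Y_j^*)$. Apply Step 1 and let $\varepsilon\to0$. ∎

## 4. Spectral gap

Call a vector $\eta$ in an $M$-$M$-bimodule *subtracial* if $\|x\eta\|\le\|x\|_2$ and $\|\eta x\|\le\|x\|_2$ for all $x\in M$.

**Proposition 3.** *Suppose there are $t_n>0$ and subtracial vectors $\eta_n\in z_{t_n}H_{t_n}$ such that $\|\eta_n\|^2\to\kappa>0$ and $\|x\eta_n-\eta_nx\|\to0$ for all $x\in M$. Then (U) holds.*

*Proof.* By Lemma 1(a), $\eta_n$ defines a functional $\omega_n\in N_*^+$ with $\omega_n(xb^\circ)=\langle x\eta_nb,\eta_n\rangle$. Every weak\* limit point of $\omega_n|_M$ is tracial, so $\omega_n|_M\to\kappa\tau$ pointwise. Put $\chi_n=\omega_n^{1/2}\in L^2(N)$.

For $v\in\mathcal G$, the functional $\omega_n\circ\operatorname{Ad}v\circ\theta_v$ is the one defined by the vector $v^*\eta_nv$. Writing $U_v\chi=v\theta_v(\chi)v^*$, we get from (F3) that
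$$\|U_v\chi_n-\chi_n\|\to0.\tag{9}$$

Let $\tilde N=(D\bar\otimes Z)\rtimes\Gamma$, which contains $\tilde M$ and $N$. Extend $\alpha_s$ and $\theta_v$ to commuting automorphisms of $\tilde N$, with $\alpha_s$ fixing $Z$ and $\theta_v$ fixing $\tilde M$. The standard form is
$$L^2(\tilde N)=L^2(D)\otimes L^2(N)=\bigoplus_g\big(L^2(D)\otimes L^2(Z)\big)u_g,$$
and we identify $L^2(N)$ with $1\otimes L^2(N)$. In this picture:

- $\theta_v$ and the right action of $M$ affect only the leg $L^2(N)$;
- $u_g$ acts on the left as $\pi(g)\otimes u_g$, where $\pi$ is the shift on $L^2(D)$;
- $\alpha_s$ multiplies the $g$-th summand by $\exp(\mathrm is\gamma(c(g)))$.

Let $Q$ be the projection onto $L^2(N)^\perp$. It commutes with $M$ and with each $U_v$, defined on $L^2(\tilde N)$ by the same formula. The computation (1) gives $\|\alpha_s\chi_n-\chi_n\|^2\le2\|Q\alpha_s\chi_n\|^2$. Also, for $y\in\tilde M$,
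$$\|\chi_ny^*\|^2=\|y\chi_n\|^2=\omega_n(E_M(y^*y))\le\|y\|_2^2.\tag{10}$$

**Claim.** *The number $\Delta(s)=\limsup_n\|\alpha_s\chi_n-\chi_n\|$ tends to $0$ as $s\to0$.*

Suppose not. Then there are $s_l\to0$ and $n_l\to\infty$ such that the vectors $\chi_l'=Q\alpha_{s_l}\chi_{n_l}$ have norms bounded away from $0$. We have $\alpha_{-s}U_v\alpha_s\chi=\theta_v\big(\alpha_{-s}(v)\chi\,\alpha_{-s}(v)^*\big)$, so (10) gives
$$\|U_v\chi_l'-\chi_l'\|\le2\|\alpha_{s_l}(v)-v\|_2+\|U_v\chi_{n_l}-\chi_{n_l}\|.$$
This tends to $0$ by (9). Also $\|x\chi_l'\|\le\|x\|_2$ for $x\in M$, again by (10).

Let $\mathcal B$ be the algebra of operators on $L^2(\tilde N)$ that commute with all the unitaries $\chi\mapsto\theta_v(\chi)v^*$. It contains $M$ and $\mathbb B(L^2(D))\otimes1$. Let $\Omega$ be a weak\* limit point of the vector functionals of $\chi_l'$ on $\mathcal B$. Then $\Omega\ne0$, $\Omega|_M\le\tau$, and $\Omega(v^*Tv)=\Omega(T)$ for $v\in\mathcal G$ and $T\in\mathcal B$.

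Both $|\Omega(xT)|$ and $|\Omega(Tx)|$ are at most $\|T\|\|x\|_2$, and the span of $\mathcal G$ is $\|\cdot\|_2$-dense in $M$. Hence $\Omega(xT)=\Omega(Tx)$ for all $x\in M$. In particular, $\Omega$ is invariant under $\operatorname{Ad}u_g$.

Products of normalized Hermite polynomials in the $\gamma_h$ form an orthonormal basis of $L^2(D)$, which $\pi$ permutes. Each nonconstant basis vector involves a nonempty finite set of coordinates $S\subset\Gamma$. For $f\in\ell^\infty(\Gamma)$, let $T_f$ multiply that vector by the average of $f$ over $S$, and let $T_f$ vanish on constants. The map $f\mapsto T_f$ is positive and equivariant, and $T_1\otimes1=Q$. So $f\mapsto\Omega(T_f\otimes1)/\Omega(1)$ is an invariant mean on $\Gamma$. This contradicts (F1) and proves the claim.

Now let $b\in B$ with $\|b\|\le1$. We have $\|(b-b^\circ)\chi_n\|=\|b\eta_n-\eta_nb\|\to0$. Applying $\alpha_s$ gives $\|(\alpha_s(b)-b^\circ)\alpha_s\chi_n\|\to0$. Hence
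$$(\alpha_s(b)-b)\chi_n=(\alpha_s(b)-b^\circ)(\chi_n-\alpha_s\chi_n)+o(1).$$
Let $n\to\infty$, using (10) and $\omega_n|_M\to\kappa\tau$. We obtain $\sqrt\kappa\,\|\alpha_s(b)-b\|_2\le2\Delta(s)$, which proves (U). ∎

## 5. Uniform convergence on $B$

**Proposition 4.** *Property (U) holds.*

*Proof.* The vector $\xi_t'=z_t\xi_t$ is subtracial and commutes with $A$. Its left and right vector functionals therefore have densities in $A'\cap M=A$. The two functionals agree on $A$, so they have the same density $a_t$, with $0\le a_t\le1$. For $K>0$ put
$$\eta_{K,t}=(a_t+Kt)^{-1/2}\xi_t'\in z_tH_t .$$
This vector commutes with $A$. It is subtracial, since both its densities equal $a_t(a_t+Kt)^{-1}$.

Disintegrate the left $A$-module $H_t$ over $X$. The squared fibre norms of $\xi'_t$ and $u_g\xi_t'u_g^*$ are $a_t$ and $u_ga_tu_g^*$. So $\eta_{K,t}$ and $u_g\eta_{K,t}u_g^*$ are obtained from these two vectors by applying the map
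$$\xi\mapsto(\|\xi\|^2+Kt)^{-1/2}\xi$$
in each fibre. The derivative of this map has norm at most $(Kt)^{-1/2}$. By (3),
$$\|u_g\eta_{K,t}u_g^*-\eta_{K,t}\|^2\le2\psi(g)/K.\tag{11}$$

**Case 1: $\sup_{t>0}\|\eta_{K,t}\|$ does not tend to $0$ as $K\to\infty$.** Choose $K_n\to\infty$ and $t_n$ so that $\eta_n=\eta_{K_n,t_n}$ satisfies $\|\eta_n\|^2\to\kappa>0$. By (11), $\|x\eta_n-\eta_nx\|\to0$ whenever $x\in M$ has a finite Fourier expansion. By subtraciality, the same holds for all $x\in M$. Proposition 3 gives (U).

**Case 2: $\sup_{t>0}\|\eta_{K,t}\|\to0$ as $K\to\infty$.** Given $\varepsilon>0$, fix $K$ with $\|\eta_{K,t}\|\le\varepsilon$ for all $t$. Let $e_t=1_{[0,Kt]}(a_t)\in A$. Then
$$\tau(1-e_t)\le2\|\eta_{K,t}\|^2\le2\varepsilon^2,\qquad\|e_tz_t\xi_t\|^2=\tau(e_ta_t)\le Kt .$$
Let $b\in B$ with $\|b\|\le1$, and let $w\in L^2(M)$ be a weak limit point of $R_t(e_tbe_t)$ as $t\to0$. Since $R_tb\to b$ and $\|e_tbe_t-b\|_2\le3\varepsilon$, we have $\|w-b\|_2\le3\varepsilon$.

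For finite $F\subset\Gamma$, put $P_Fx=\sum_{g\in F}x_gu_g$. The operator $\delta P_F$ is bounded. If $\zeta$ is a test vector with all $h_l\in F$, then $\langle\delta x,\zeta\rangle=\langle\delta P_Fx,\zeta\rangle$ for $x\in\operatorname{dom}\delta$. Proposition 2 therefore gives
$$|\langle\delta P_Fw,\zeta\rangle|^2\le\lim_{t\to0}4K\big(\|\zeta\|_2^2+C_\zeta Kt\big)=4K\|\zeta\|_2^2 .$$
The vector $\delta P_Fw$ is a limit of such test vectors, so $\|\delta P_Fw\|_2\le2\sqrt K$ for every $F$. By (2), $\|\alpha_sw-w\|_2\le2\sqrt K|s|$. Hence
$$\|\alpha_s(b)-b\|_2\le6\varepsilon+2\sqrt K\,|s| .$$
Since $K$ does not depend on $b$, (U) follows. ∎

## 6. Proof of Theorem B

Suppose that $A$ and $B$ are not unitarily conjugate, and take unitaries $b_n\in B$ as in (F2). We first show that, for any unitaries $b_n'\in M$,
$$\langle b_n\xi b_n',\xi'\rangle\to0\qquad\text{for all }\xi,\xi'\in L^2(\tilde M)\ominus L^2(M).\tag{12}$$
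By linearity and density, we may take $\xi=fx$ and $\xi'=f'x'$, where $x,x'\in M$ and $f,f'\in D$ have mean zero and depend on finitely many coordinates. The inner product is then $\tau\big(x'^*E_M(\bar f'b_nf)\,xb_n'\big)$, and
$$E_M(\bar f'b_nf)=\sum_g\langle g\cdot f,f'\rangle\,E_A(b_nu_g^*)u_g .$$
By independence, only finitely many coefficients $\langle g\cdot f,f'\rangle$ are nonzero. So this sum tends to $0$ in $\|\cdot\|_2$, proving (12).

By Proposition 4, fix $s\ne0$ such that $\|\alpha_s(b)-b\|_2\le\frac14$ on the unit ball of $B$. Let $v\in\mathcal G$ and put $b_n'=v^*b_n^*v\in B$. Applying $\alpha_s$ to $v=b_nvb_n'$ gives
$$\|b_n\alpha_s(v)b_n'-\alpha_s(v)\|_2\le\tfrac12 .$$
Thus $\xi=(1-E_M)\alpha_s(v)$ satisfies $\|b_n\xi b_n'-\xi\|_2\le\frac12$. By (12), the left side tends to $\sqrt2\|\xi\|_2$. So (1) yields
$$\|\alpha_s(v)-v\|_2\le\tfrac12\qquad\text{for all }v\in\mathcal G .$$

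Let $y\in\tilde M$ be the element of least $\|\cdot\|_2$-norm in the $\|\cdot\|_2$-closed convex hull of $\{v^*\alpha_s(v):v\in\mathcal G\}$. Then $\|y-1\|_2\le\frac12$. By uniqueness, $v^*y\alpha_s(v)=y$ for all $v\in\mathcal G$. Since $\mathcal G$ generates $M$, it follows that $y\alpha_s(x)=xy$ for all $x\in M$. Taking $x=u_g$, we get
$$2-2\exp(-s^2\psi(g)/2)=\|\alpha_s(u_g)-u_g\|_2^2\le4\|y-1\|_2^2\le1\qquad\text{for all }g\in\Gamma .$$
So $\psi$ is bounded, contrary to the choice of $c$. This proves Theorem B, and with it Theorem A. ∎
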